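\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{col}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Blow-up near the uniform magnetic field]{Finite time blow-up arbitrarily close to the uniform field for three-dimensional viscous non-resistive MHD}
\author{Claude}
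\date{Autonomous unpublished manuscript}

\begin{abstract}
A uniform magnetic field is known to stabilize the three-dimensional viscous, non-resistive, incompressible MHD system against small, smooth and localized perturbations. We show that this fails for H\"older continuous perturbations, and that it fails by a singularity in finite time. For some $\alpha>0$ there are perturbations of the uniform field which are arbitrarily small in $C^\alpha\cap H^r$, $r<\frac32$, and for which the magnetic field becomes unbounded in finite time. There is no force and the fluid starts at rest. The perturbations have arbitrarily small support, are smooth outside one point, and satisfy the admissibility condition of Xu and Zhang. They consist of nested thin needles parallel to the field. The cross-section of each needle carries a finite planar cascade, which turns a weak hyperbolic strain into a stronger one. The needles are assembled into an exact solution by a Lagrangian stability estimate in which the uniform field causes no exponential loss.
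\end{abstract}

\maketitle

\section{Introduction}

We study the stability of the state $(u,b)=(0,e_3)$, $e_3=(0,0,1)^T$, for the incompressible magnetohydrodynamic (MHD) system with viscosity and without resistivity:
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\p_tb+u\cdot\na b=b\cdot\na u,\qquad (t,x)\in\R^+\times\R^3,\\
&\p_tu+u\cdot\na u-\D u+\na P=b\cdot\na b,\\
&\dv u=\dv b=0,\\
&(u,b)|_{t=0}=(u_0,b_0).
\end{aligned}\right.
\end{equation}
Here $u$ is the velocity, $b$ is the magnetic field and $P$ is the total pressure. The system can be solved locally in time for $b_0\in H^r$, $r>\frac32$ \cite{FMRR}, and for $b_0$ in critical Besov spaces \cite{CMRR,LTY}. Such fields are continuous but need not be Lipschitz. Whether regular solutions can break down in finite time is the basic question about \eqref{mhd}.

Near a uniform field, the known theorems say that they do not. For the ideal system this goes back to Bardos, Sulem and Sulem \cite{BSS}. For \eqref{mhd} it was proved by Lin, Xu and Zhang \cite{LXZ} in two dimensions and by Xu and Zhang \cite{XZ} in three. The theorem of \cite{XZ} assumes that $b_0-e_3$ has bounded support in $x_3$, satisfies an admissibility condition, and is small in a Besov space of order greater than $3$. Abidi and Zhang \cite{AZ} removed the admissibility condition, Deng and Zhang \cite{DZ} obtained decay rates, and Tan and Wang \cite{TW} treated a slab. These works support the idea, traced in \cite{XZ} to Califano and Chiuderi \cite{CC}, that a magnetized plasma is dissipative even when it has no resistivity.

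In all these three-dimensional results the perturbation is small in a norm stronger than the Lipschitz norm. This is much more than is needed to solve the equations locally. One may therefore ask whether the uniform field stabilizes every small, localized perturbation for which the evolution is well defined, or whether it can fail to prevent a singularity.

The negative results for \eqref{mhd} that we know of in the literature are of a different type. Chen, Nie and Ye \cite{CNY}, Ban, Guo and Guo \cite{BGG}, Wan, Ye and Yin \cite{WYY} and Wang \cite{W} prove norm inflation in spaces at or below the threshold of local well-posedness. Dai and Yang \cite{DY} prove blow-up for a one-dimensional model. For the Euler equations, singularities with H\"older continuous vorticity were found by Elgindi \cite{E}. Constructions with infinitely many separated pieces were given by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} and by Bang and Cheskidov \cite{BC}.

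To state our result we need two definitions. The first is the structural condition of \cite{XZ}.

\begin{defi}
A field $b_0$ with $b_0\cdot e_3\equiv1$ is \emph{admissible} if $\int_\R(b_0-e_3)(\gamma(t))\,dt=0$ for every integral curve $\gamma$ of $b_0$. In other words, every field line leaves the perturbed region on the vertical line along which it entered.
\end{defi}

\begin{defi}
A \emph{$C^\alpha$ solution} of \eqref{mhd} on $[0,T)$ is a distributional solution such that
\[
(u,b-e_3)\in C([0,T);L^2),\qquad \na u\in L^2_{\rm loc}([0,T);L^2),\qquad (\na u,b,P)\in C([0,T);C^\alpha).
\]
\end{defi}

A $C^\alpha$ solution is determined by its initial data; see Appendix \ref{appB}. Our main result is the following.

\begin{thm}\label{main}
Let $0\le r<\frac32$. There is $\alpha\in(0,1)$ with the following property. For every $\e>0$ there is an admissible divergence-free field $b_0$, smooth outside one point, such that
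\begin{equation}\label{small}
b_0\cdot e_3\equiv1,\qquad \supp(b_0-e_3)\subset\{|x|\le\e\},\qquad \|b_0-e_3\|_{C^\alpha}+\|b_0-e_3\|_{H^r}\le\e,
\end{equation}
and such that \eqref{mhd} with data $(0,b_0)$ has a $C^\alpha$ solution on a bounded interval $[0,T^*)$ with
\begin{equation}\label{blow}
\limsup_{t\to T^*}\|b(t)\|_{L^\infty}=\infty,\qquad \int_0^{T^*}\|\na u\|_{L^\infty}\,dt=\infty,\qquad \sup_{t<T^*}\|u(t)\|_{L^\infty}\le\e.
\end{equation}
\end{thm}

The proof also gives a statement about smooth solutions.

\begin{col}\label{cor}
For every $\e>0$ there are $T^*<\infty$, times $t_n<T^*$ and admissible fields $b_0^n\in e_3+C_c^\infty$ satisfying \eqref{small}, such that the smooth solution with data $(0,b_0^n)$ exists on $[0,t_n]$ and $\|b^n(t_n)\|_{L^\infty}\to\infty$.
\end{col}

\begin{rmk}
{\rm (1)} The data satisfy the structural assumptions of \cite{XZ}. Hence the smallness required there cannot be weakened to smallness in $C^\alpha\cap H^r$, even for $C_c^\infty$ perturbations. The exponent $\alpha$ does not depend on $\e$.

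{\rm (2)} The singularity is not caused by a magnetic null or a closed field line: all lines of $b_0$ are graphs over the $x_3$-axis. Nor is it caused by a large velocity, in view of the last bound in \eqref{blow}.

{\rm (3)} The exponent $\alpha$ is small and we do not compute it. We do not obtain blow-up from smooth data, or from data in $H^r$ with $r>\frac32$. That problem is not settled here.

{\rm (4)} Several ideas are borrowed. Many weak scales adding up to a strong hyperbolic strain are the mechanism of \cite{E,CMZ}; see also Kiselev and \v Sver\'ak \cite{KS}. The use of a sequence of exact smooth solutions, each adding a structure in the almost affine flow of the previous one, follows the Euler construction \cite{OAI}, as presented in \cite{Z}. Lemma \ref{stokes} is a striated regularity estimate in the manner of Chemin \cite{Ch}. Section \ref{s5} uses the Lagrangian form of the Lorentz force from \cite{LXZ,XZ}.
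\end{rmk}

\noindent{\bf Notation.} We write $x=(x_h,x_3)$, $\na^\perp=(\p_2,-\p_1)$, $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $\|\cdot\|=\|\cdot\|_2$. The H\"older seminorm of exponent $\frac12$ is denoted by $[\,\cdot\,]$. We set $(\na u)_{ij}=\p_ju_i$ and $(\dv F)_i=\p_jF_{ij}$. A vector field $f$ is \emph{symmetric} if $f(\mathcal Rx)=\mathcal Rf(x)$ for the two reflections $x_1\mapsto-x_1$ and $x_2\mapsto-x_2$.

Each step of the construction has a large parameter $K$ and a length $\ell=K^{-M}$. In an expression $K^C$, the exponent $C$ never depends on $K$, on $M$ or on the step. We choose $M$ after the finitely many such exponents, and we take $K$ large after $M$. Thus $K^C\ell^c$ is as small as we wish for every fixed $c>0$, and $\log(1/\ell)\le K$.

\section{Planar reduction of \eqref{mhd}}\label{s2}

Consider a horizontal perturbation which is very thin compared with its vertical length, and which lies in an affine flow. Each cross-section then evolves, to leading order, by the planar Stokes--magnetic system
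\begin{equation}\label{pl}
\left\{\begin{aligned}
&\p_tB+U\cdot\na B=B\cdot\na U,\qquad U=A(t)(y_1,-y_2)+V,\qquad y\in\R^2,\\
&-\D V+\na Q=s\,d(t)^2\dv(B\otimes B),\qquad \dv V=0,\\
&B|_{t=0}=\na^\perp\phi.
\end{aligned}\right.
\end{equation}
Here $V$ and $Q$ decay at infinity, $A$ is the ambient strain, and $d\approx1$ accounts for an ambient dilation. The parameter $s\in[0,1]$ is the squared amplitude of the cross-section. We take $\phi\in C_c^\infty$ odd in both variables, so that $B$ and $V$ are symmetric. We set
\[
a(t;s)=\p_1V_1(t,0;s),\qquad \mathcal N(t)=\sup_{0\le s\le1}\bigl(\|\na V\|_\infty+\|Q\|_\infty+s\|B\|_\infty^2\bigr).
\]
Fix $\omega=10^{-4}$ and $C_1=8/\omega$.

\begin{defi}
A \emph{driver} is a triple $(A,\tau,S)$ with $\tau\ge0$, $S>0$ and $A$ smooth on $[0,\tau+C_1/S]$, such that
\begin{equation}\label{driver}
S\min(1,e^{\xi/4})\le A\le100S,\qquad\text{where}\quad \xi(t)=\int_\tau^tA\,dt'.
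\end{equation}
\end{defi}

The first proposition says that a planar field can create a driver, and can turn a given driver into a much stronger one.

\begin{prop}\label{P1}
There are absolute constants $\eta>0$ and $C_*\ge1$ such that the following holds for large $K$. Assume one of the following.
\begin{itemize}
\item[(I)] $A\equiv0$, $d\equiv1$ and $\tau=0$.
\item[(II)] $(A,\tau,S)$ is a driver with $K^{-3}\le S\le K^\omega$ and $\tau+C_1/S\le K^3$. Moreover $\int A\,dt\le\log K$, and $d$ is smooth with $|d-1|\le\eta$ and $|d'|\le1$.
\end{itemize}
Then there are $\phi$, $s_*\in(0,1]$, $\tau'\ge\tau$ and $S'>0$ such that \eqref{pl} has a smooth solution on $[0,T]$, $T=\tau'+C_1/S'$, for every $s\in[0,1]$. It has these properties.
\begin{itemize}
\item[(a)] $B=\na^\perp\phi(t,y;s)$, where $\phi(t,\cdot\,;s)$ is supported in $\{K^{-C}\le|y|\le K^C\}$, and $|\na^k\p_s^i\phi|\le K^{C(k,i)}$ for all $k,i$.
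\item[(b)] $\mathcal N(t)\le C_*/(T-t+1/S')$. In case {\rm(II)}, also $\mathcal N(t)\le C_*Se^{\xi(t)/2}$ for $t\le\tau$.
\item[(c)] Let $A'=A+a(\cdot\,;s_*)$ and $\xi'(t)=\int_{\tau'}^tA'\,dt'$. Then
\[
2S'\min(1,e^{\xi'/4})\le A'\le96S'\ \text{ on }[0,T],\qquad S'e^{\xi'/2}\le K^{-1/5}\ \text{ on }[0,\tau].
\]
\item[(d)] In case {\rm(I)}, $\tau'=0$ and $S'=K^{-2}/4$. In case {\rm(II)},
\[
\tau<\tau',\qquad T\le\tau+C_1/S,\qquad K^{\omega/3}S\le S'\le K^{2\omega},\qquad s_*\|B(\tau';s_*)\|_\infty^2\ge S'/C_*.
\]
\end{itemize}
\end{prop}

The second proposition turns an approximate solution of \eqref{mhd} into an exact one.

\begin{prop}\label{P2}
Let $0<\sigma\le\frac1{24}$. There is an integer $m\ge4$, depending only on $\sigma$, such that the following holds for $M$ and $K$ large and $\ell=K^{-M}$. Let $T\le K^3$, and let $\kappa\in C^1([0,T])$ satisfy
\begin{equation}\label{kap}
K^{-3}\le\kappa\le K^C,\qquad 0\le\kappa'\le\kappa^2,\qquad \int_0^T\kappa\,dt\le C\log K.
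\end{equation}
Let $(\wt u,\wh b-e_3,\wt p)\in C^1([0,T];H^\infty)$ with $\dv\wt u=\dv\wh b=0$. Assume that on $[0,T]$
\begin{gather}
\|\na\wt u\|_\infty+\|\wt p\|_\infty+\|\wh b-e_3\|_\infty^2\le\kappa,\qquad \|\p_3\na\wt u\|_3\le\kappa^{3/2},\label{Ha}\\
\|\wt u\|_\infty+\ell\|\na^2\wt u\|_\infty+\ell^{2\sigma}\|\na\wh b\|_3+\ell^m\|(\wt u,\wh b-e_3,\wt p)\|_{H^m}\le K^C,\label{Hb}
\end{gather}
and that
\begin{equation}\label{Hc}
\begin{gathered}
\p_t\wt u+\wt u\cdot\na\wt u-\D\wt u+\na\wt p-\wh b\cdot\na\wh b=\dv R,\qquad
\p_t\wh b+\wt u\cdot\na\wh b-\wh b\cdot\na\wt u=f,\\
\|R\|+\|f\|\le K^C\ell^{\frac32+3\sigma}.
\end{gathered}
\end{equation}
Then the solution of \eqref{mhd} with data $(\wt u,\wh b)|_{t=0}$ is smooth on $[0,T]$. It satisfies $\|(u,b-e_3,P)\|_{H^m}\le K^C\ell^{-m}$ and, with $w=u-\wt u$,
\begin{equation}\label{close}
\ell^{-1}\|w\|_\infty+\ell^{-1}\|(w,b-\wh b)\|+\|\na w\|_\infty+\|\na^2w\|_3+\|b-\wh b\|_\infty+\|P-\wt p\|_\infty\le\ell^{\sigma/2}.
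\end{equation}
\end{prop}

\noindent{\bf Scheme of the proof and organization of the paper.}
Small data produce a small strain, so the singularity needs a long time to form. The uniform field acts at a rate of order one during all of this time. A direct use of Gronwall's inequality would lose a factor $e^{CT}$, and no perturbation that is small in $C^\alpha$ with small support could compensate for it. The point of Proposition \ref{P2} is that only $\int\kappa\,dt$ is exponentiated, and that $\kappa$ may be much smaller than $1$. All losses are then powers of $K$, and they are beaten by making the perturbation thin.

Section \ref{s3} explains the mechanism and proves an estimate for the planar Stokes system. Proposition \ref{P1} is proved in Section \ref{s4}, and Proposition \ref{P2} in Section \ref{s5}. In Section \ref{s6} we alternate the two propositions and prove Theorem \ref{main}. The appendices contain the dependence on $s$ and the uniqueness statement.

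\section{Preliminary}\label{s3}

\subsection{Heuristic analysis}
Nothing in this subsection is used in the proofs. The linearization of \eqref{mhd} at $(0,e_3)$ damps a magnetic mode of high frequency $k$ at the rate $k_3^2/|k|^2$. A needle of width $\ell$ and length $L\gg\ell$ is therefore hardly damped before the time $L^2/\ell^2$.

Inside the needle, take a small patch of field parallel to $e_1$, in a flow which stretches $e_1$ and compresses $e_2$ by a factor $e^\lambda$. The field is amplified by $e^\lambda$, and the patch slides along a hyperbola toward the $y_1$-axis. Once it is close to that axis, its tension pulls fluid away from the origin and reinforces the strain there. We arrange that the $j$-th patch arrives when $\lambda\approx j\delta$, with a strength proportional to $\delta e^{\omega j\delta}$. Summing over the patches gives $\lambda'\approx Se^{\omega\lambda}$, and this equation blows up. Each patch is weak compared with the sum, so it is almost passive. Initially it is smaller by a factor $e^{-j\delta}$, which gives H\"older continuity. A localized divergence-free field can be almost parallel to $e_1$ only if it oscillates quickly in $y_2$. This is why we need the next lemma.

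\subsection{An estimate for the planar Stokes system}
The decaying solution of $-\D V+\na Q=\dv F$, $\dv V=0$, in $\R^2$ is $V=\mathcal G*\dv F$, where
\[
\mathcal G_{ij}(y)=\frac1{4\pi}\Bigl(-\delta_{ij}\log|y|+\frac{y_iy_j}{|y|^2}\Bigr).
\]
Away from $\supp F$, the function $\na^kV$ is given by a kernel which is homogeneous of degree $-1-k$. If $0\notin\supp F$, then $\p_1V_1(0)=\int\mathcal K:F\,dy$, where $\mathcal K$ is smooth and homogeneous of degree $-2$, and
\begin{equation}\label{ker}
\mathcal K_{11}(y)=\p_1^2\mathcal G_{11}(y)=\frac{y_1^4-6y_1^2y_2^2+y_2^4}{4\pi|y|^6}=\frac{\cos(4\arg y)}{4\pi|y|^2}.
\end{equation}

\begin{lem}\label{stokes}
Let $F=G\otimes Z$, where $Z$ is supported in a disc of radius $\rho$. Then
\[
\|\na V\|_\infty+\|Q\|_\infty+\rho^{\frac12}[\na V]\ls\bigl(\|G\|_\infty+\rho^{\frac12}[G]\bigr)\bigl(\|Z\|_\infty+\rho^{\frac12}\|\dv Z\|_4\bigr),
\]
where the norms of $G$ are taken on $\supp Z$.
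\end{lem}

\begin{proof}
By scaling, let $\rho=1$. Extend $G$ to $\R^2$ with comparable norms, and call the right-hand side $\mathcal M$. Let $\D_n=\psi_n*{}$ be the homogeneous Littlewood--Paley blocks \cite{BCD}. Then
\[
\D_n\dv F(y)=\int\na\psi_n(y-y')\cdot Z(y')\,\bigl(G(y')-G(y)\bigr)\,dy'+G(y)\,(\psi_n*\dv Z)(y).
\]
Hence $\|\D_n\dv F\|_\infty\ls2^{n/2}\mathcal M$. The maps $\dv F\mapsto(\na V,Q)$ are smooth homogeneous multipliers of degree $-1$, so $\|\D_n(\na V,Q)\|_\infty\ls2^{-n/2}\mathcal M$. For $n\le0$ we also have the bound $2^{2n}\|F\|_1\ls2^{2n}\mathcal M$. Summing in $n$ proves the lemma.
\end{proof}

\section{The planar cascade}\label{s4}

In this section we prove Proposition \ref{P1}. It involves small absolute constants $\eta$, $q$ and $\delta$, chosen in this order. In Lemmas \ref{L1}--\ref{L3}, implicit constants do not depend on $\delta$, $K$ or $s$. Exponents of $K$, and the constant $C_*$, may depend on $\delta$.

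\subsection{The data and the strain at the origin}
Fix $\theta\in C_c^\infty((1,2)^2)$ with $\int\theta^2z_1^{-2}\,dz=2\pi$. We define an integer $J$, strengths $c_j$ and offsets $\mu_j$ by
\begin{align*}
\text{(I)}&\quad J=\lfloor1/\delta\rfloor,& c_j&=\delta K^{-2},& \mu_j&=-2;\\
\text{(II)}&\quad J=\lfloor\delta^{-1}\log K\rfloor,& c_j&=\omega\delta S(1+\omega\delta)^j,& \mu_j&=\int_0^\tau A\,dt+j\delta.
\end{align*}
Let $N=\delta^{-1}\max(1,e^{2\mu_J})$. Let $\Theta(z)=\theta(z)\sin(Nz_2)$ in the first quadrant, extended to be odd in both variables. Put
\[
\phi=\sum_{j=0}^J\phi_j,\qquad \phi_j(y)=\sqrt{c_j}\,q^jN^{-1}\Theta(z),\qquad z=q^{-j}(e^{\mu_j}y_1,e^{-\mu_j}y_2).
\]
For small $q$ the supports of the $\phi_j$ are disjoint. All derivatives of $\phi$ are bounded by powers of $K$. Write $\na^\perp\phi_j=(w_1,w_2)$. Since $N\ge\delta^{-1}$ and $N\ge\delta^{-1}e^{2\mu_j}$, in the first quadrant we have
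\begin{equation}\label{w}
w_1=\sqrt{c_j}\,e^{-\mu_j}\bigl(\theta(z)\cos(Nz_2)+O(\delta)\bigr),\qquad w_2=O\bigl(\delta\sqrt{c_j}\,e^{-\mu_j}\bigr).
\end{equation}
In the variable $z$, the operator $\na^\perp\phi_j\cdot\na$ equals $\sqrt{c_j}\,q^{-j}\bigl(O(1)\p_{z_1}+O(N^{-1})\p_{z_2}\bigr)$. Therefore
\begin{equation}\label{dw}
|\na^\perp\phi_j\cdot\na w_k|\ls c_je^{-\mu_j}q^{-j},\qquad k=1,2.
\end{equation}

Fix $s$. By standard $H^n$ estimates, \eqref{pl} has a smooth solution for as long as $\|\na V\|_\infty+s\|B\|_\infty^2$ stays bounded; see \eqref{Hn} below. Let $X$ be the flow of $U$. Then $B=\sum B_j$, where $B_j\circ X=w_1\p_1X+w_2\p_2X$, and the $B_j$ have disjoint supports. Hence $V=\sum V_j$, where $V_j$ is generated by $sd^2B_j\otimes B_j$. By symmetry, $V_j(0)=0$ and $\na V_j(0)=a_j\diag(1,-1)$ for some $a_j(t)$. Define
\begin{gather*}
A_j=A+\sum_{i<j}a_i,\qquad \lambda_j=\int_0^tA_j\,dt',\qquad \xi_j=\lambda_j-\mu_j\qquad(0\le j\le J+1),\\
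R_j=q^je^{-\xi_j},\qquad \Gamma_j=sc_j\min(1,e^{\xi_j/2})\qquad(0\le j\le J).
\end{gather*}
We work on a time interval on which the following bootstrap assumption holds. For all $j\le J$, and all $y,y'\in\supp\phi_j$ in the first quadrant,
\begin{equation}\label{boot}
\begin{gathered}
\Bigl|\log\frac{X_1(y)}{e^{\lambda_j}y_1}\Bigr|+\Bigl|\log\frac{X_2(y)}{e^{-\lambda_j}y_2}\Bigr|\le\eta,\qquad |e^{-\lambda_j}\p_1X(y)-e_1|\le\eta,\qquad |e^{-\lambda_j}\p_2X(y)|\le2,\\
e^{-\lambda_j}|\na X(y)-\na X(y')|\le\bigl(|X(y)-X(y')|/R_j\bigr)^{\frac12}.
\end{gathered}
\end{equation}

\begin{lem}\label{L1}
If $\eta$ and $\delta$ are small, then \eqref{boot} implies
\begin{equation}\label{aj}
|a_j|\le8sc_j\min(1,e^{4\xi_j}),\qquad\text{and}\qquad a_j\ge\tfrac12sc_j\quad\text{when }\xi_j\ge2.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{w} and \eqref{boot}, in the first quadrant
\begin{equation}\label{Bj}
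B_j\circ X=\sqrt{c_j}\,e^{\xi_j}\bigl(\theta(z)\cos(Nz_2)e_1+O(\eta+\delta)\bigr).
\end{equation}
Moreover $X=q^j(e^{\xi_j}z_1,e^{-\xi_j}z_2)$, up to a relative error $O(\eta)$ in each coordinate. We insert this in \eqref{ker}, use that $X$ preserves area, and add the four quadrants. An integration by parts in $z_2$ replaces $\cos^2(Nz_2)$ by $\frac12$, with an error $O(N^{-1})$. This gives
\[
a_j=sd^2c_j\bigl(k(\xi_j)+O(\eta+\delta)\min(1,e^{4\xi_j})\bigr),\qquad
k(\xi)=\frac1{2\pi}\int\theta^2\,\frac{\cos\bigl(4\arg(z_1,e^{-2\xi}z_2)\bigr)}{z_1^2+e^{-4\xi}z_2^2}\,dz.
\]
Since $\frac12\le z_2/z_1\le2$ on $\supp\theta$, we have $|k(\xi)|\le\min(1,4e^{4\xi})$, and $k(\xi)\ge\frac34$ for $\xi\ge2$.
\end{proof}

\subsection{The front}
In this subsection we treat case (II). A patch may oppose the strain before $\xi_j$ reaches $2$. We show that the patches which have passed this value prevail. Set
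\[
S_j=S+s\sum_{i<j}c_i,\qquad S^\sharp=S(1+\omega\delta)^{J+1}\in[K^{\omega/2}S,\,2K^\omega S].
\]
Then $sS^\sharp\le S_{J+1}\le S^\sharp$, and
\begin{equation}\label{cS}
\omega\delta(S_j-S)\le sc_j\le\omega\delta S_j.
\end{equation}
Note that $\xi_0=\xi$ and $\xi_j(0)\le0$. Let $t_j=t_j(s)$ be the first time at which $\xi_j=2$, with $t_j=\infty$ if there is none. Define the absolute constants
\[
s_0=e^{-\omega(400C_1+1)},\qquad C_2=1+\frac{8C_1}{s_0},\qquad C_3=2C_1+\frac{12}\omega+C_2,\qquad \xi_*=2+100C_3,
\]
and the interval
\[
I(s)=\bigl[0,\ \min\bigl(\tau+C_1/S,\ t_{J+1}+C_2/S^\sharp\bigr)\bigr].
\]

\begin{lem}\label{L2}
Suppose that \eqref{aj} holds on an initial subinterval of $I(s)$. Then the following hold on that subinterval.
\begin{gather}
\tfrac14S_j\min(1,e^{\xi_j/4})\le A_j\le100S+8(S_j-S)\le100S_j,\label{Aj}\\
\int_0^t\Gamma_j\,dt'\le4\omega\delta\bigl(4+\max(\xi_j,0)\bigr),\label{intG}\\
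|\xi_{j+1}-\xi_j+\delta|\le\delta/2\quad\text{whenever }\xi_j\le2.\label{step}
\end{gather}
If $t_j$ is finite, then $t_{j+1}\ge t_j+\delta/(200S_{j+1})$, and $t_{j+1}\le t_j+6\delta/S_{j+1}$ unless the subinterval ends earlier. Finally,
\begin{equation}\label{rest}
t-t_j\le C_3/S_j\quad\text{for }t\ge t_j,\qquad\text{and}\qquad \xi_j\le\xi_*.
\end{equation}
\end{lem}

\begin{proof}
The upper bound in \eqref{Aj} follows from \eqref{driver} and \eqref{aj}. Suppose that the lower bound holds for some $j\le J$. Then $\xi_j$ increases, and using it as the variable of integration together with \eqref{cS} gives \eqref{intG}. Since $|a_j|\le8\Gamma_j$, we get $\int_0^t|a_j|\le192\omega\delta\le\delta/2$ as long as $\xi_j\le2$. As $\xi_{j+1}-\xi_j=-\delta+\int_0^ta_j$, this is \eqref{step}.

We prove the lower bound in \eqref{Aj} by induction on $j$. For $j=0$ it follows from \eqref{driver}. Let $j\ge1$ and fix $t$. If $\xi_i>2$ for all $i<j$, then $A\ge S$ and $A_j\ge S_j/2$. Otherwise let $l<j$ be the least index with $\xi_l\le2$. By \eqref{step} and \eqref{cS}, for $l\le i\le j$,
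\begin{equation}\label{tail}
\xi_i\le\xi_l-(i-l)\delta/2,\qquad S_i\le S_le^{\omega\delta(i-l)}.
\end{equation}
Using $\min(1,e^{4x})\le e^x$, we obtain
\[
\sum_{l\le i<j}|a_i|\le8\omega\delta S_le^{\xi_l}\sum_{n\ge0}e^{-n\delta/4}\le40\omega S_le^{\xi_l}\le300\omega S_l\min(1,e^{\xi_l/4}).
\]
On the other hand $A_l\ge\frac12S_l\min(1,e^{\xi_l/4})$. For $l=0$ this is \eqref{driver}, and for $l\ge1$ it holds because $\xi_i>2$ for all $i<l$. Hence $A_j\ge\frac25S_l\min(1,e^{\xi_l/4})$. By \eqref{tail}, $S_l\ge S_je^{-2\omega(\xi_l-\xi_j)}$. Since $\xi_j\le\xi_l\le2$,
\[
e^{-2\omega(\xi_l-\xi_j)}\min(1,e^{\xi_l/4})\ge e^{-4\omega}\min(1,e^{\xi_j/4}).
\]
This proves \eqref{Aj}.

By \eqref{step}, $\xi_{j+1}(t_j)\in[2-\frac32\delta,2-\frac12\delta]$. With \eqref{Aj}, this gives the two bounds for $t_{j+1}$.

We turn to \eqref{rest}; note that $t_j\ge\tau$. If $S_j\le2S$, then $t-t_j\le C_1/S\le2C_1/S_j$. If $S_j>2S$, then $S_{i+1}\ge(1+\omega\delta/2)S_i$ for $i\ge j$ by \eqref{cS}. Hence
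\[
t-t_j\le\sum_{i>j}\frac{6\delta}{S_i}+\frac{C_2}{S^\sharp}\le\frac{12/\omega+C_2}{S_j}.
\]
In both cases $t-t_j\le C_3/S_j$, and $\xi_j\le2+100S_j\cdot C_3/S_j=\xi_*$.
\end{proof}

In case (I) we put $I(s)=[0,4C_1K^2]$. Then \eqref{aj} and induction on $j$ give $\xi_j\ge2$ and $0\le A_j\le16K^{-2}$. Thus, in both cases, \eqref{boot} implies
\begin{equation}\label{out}
A_j\ge0,\qquad \xi_j\le\xi_*,\qquad \int\Gamma_j\,dt\ls\delta\qquad\text{on }I(s).
\end{equation}

\subsection{Control of the flow}
\begin{lem}\label{L3}
If $q$ and then $\delta$ are small, the solution exists on $I(s)$ and satisfies \eqref{boot} there. Moreover,
\begin{equation}\label{NG}
\|\na V\|_\infty+\|Q\|_\infty+s\|B\|_\infty^2\ls\sum_j\Gamma_j.
\end{equation}
\end{lem}

\begin{proof}
Assume \eqref{boot}, and hence \eqref{out}, on an initial subinterval of $I(s)$. Put $\Lambda=10e^{2\xi_*}$. Then
\[
\supp B_j\subset\mathcal D_j:=\{y:\ |y_2|\ge R_j/2,\ |y|\le\Lambda R_j\}.
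\]
For small $\delta$, \eqref{out} gives $|\xi_{j+1}-\xi_j|\le2$. We choose $q=e^{-2}/(8\Lambda)$, so that $R_{j+1}\le R_j/(8\Lambda)$.

\smallskip\noindent\emph{The field of one patch.} In each quadrant,
\[
B_j\otimes B_j=\sum_{k=1,2}G_k\otimes Z_k,\qquad G_k=\p_kX\circ X^{-1},\qquad Z_k=(w_k\circ X^{-1})B_j.
\]
By \eqref{boot}, $\|G_k\|_\infty+R_j^{1/2}[G_k]\ls e^{\lambda_j}$. By \eqref{w}, $\|Z_k\|_\infty\ls c_je^{\lambda_j-2\mu_j}$. Since $\dv Z_k=(\na^\perp\phi_j\cdot\na w_k)\circ X^{-1}$, and since the support has area at most $q^{2j}$, \eqref{dw} gives $\|\dv Z_k\|_4\ls c_je^{-\mu_j}q^{-j/2}$. Lemma \ref{stokes} with $\rho=\Lambda R_j$ yields
\begin{equation}\label{own}
\|\na V_j\|_\infty+\|Q_j\|_\infty+R_j^{\frac12}[\na V_j]\ls sc_j\bigl(e^{2\xi_j}+e^{\xi_j/2}\bigr)\ls\Gamma_j.
\end{equation}
Together with \eqref{Bj}, this proves \eqref{NG}. Since $s\|B_j\|^2\ls\Gamma_jR_j^2$, the kernel bounds also give
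\begin{equation}\label{far}
|\na^2V_j|\ls\frac{\Gamma_j}{R_j}\ \text{ for }|y|\le\frac{R_j}4,\qquad
|\na^kV_j|\ls\frac{\Gamma_jR_j^2}{|y|^{1+k}}\ \text{ for }|y|\ge2\Lambda R_j,\ k\le2.
\end{equation}

\noindent\emph{The flow on $\mathcal D_j$.} Let $E_j=\na U-A_j\diag(1,-1)$, that is,
\[
E_j=\sum_{i<j}\bigl(\na V_i-\na V_i(0)\bigr)+\na V_j+\sum_{i>j}\na V_i.
\]
Let $\epsilon_j=\sum_i2^{-|i-j|}\Gamma_i$, so that $\int\epsilon_j\,dt\ls\delta$. By \eqref{own} and \eqref{far}, on the convex set $\mathcal D_j\cap\{y_2>0\}$,
\[
\|E_j\|_\infty+R_j^{\frac12}[E_j]\ls\epsilon_j,\qquad |U_2+A_jy_2|\ls\epsilon_jR_j\ls\epsilon_jy_2.
\]
Since $U_1(0,y_2)=0$, we also get $|U_1-A_jy_1|\ls\epsilon_j|y_1|$. Integrating along trajectories, we find that the first quantity in \eqref{boot} is $O(\delta)$.

Next, the vectors $g_k=e^{-\lambda_j}\p_kX$ solve
\[
\p_tg_k=\bigl(\diag(0,-2A_j)+E_j\circ X\bigr)g_k,\qquad g_k(0)=e_k.
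\]
As $A_j\ge0$, it follows that $|g_1-e_1|\ls\delta$ and $|g_2|\le1+O(\delta)$.

Finally, let $\rho(t)=|X(t,y)-X(t,y')|/R_j(t)$. We have $|\na U|\le A_j+O(\epsilon_j)$ in operator norm on the segment between the two points, and $R_j'=-A_jR_j$. Hence $\rho'\ge-O(\epsilon_j)\rho$, and $\rho(t')\le2\rho(t)$ for $t'\le t$. Subtracting the equations for $g_k(y)$ and $g_k(y')$, we obtain
\[
|g_k(t,y)-g_k(t,y')|\ls\int_0^t\epsilon_j\,\rho^{\frac12}\,dt'\ls\delta\rho(t)^{\frac12}.
\]
For small $\delta$, all inequalities in \eqref{boot} are strictly improved. By continuity and \eqref{NG}, the solution and \eqref{boot} extend to all of $I(s)$.
\end{proof}

\subsection{Proof of Proposition \ref{P1}}
In case (I) take $s_*=1$, $\tau'=0$ and $S'=K^{-2}/4$. Then $I(s)=[0,T]$, and $\frac12K^{-2}\le A'\le16K^{-2}$ by \eqref{aj}. Moreover $\sum\Gamma_j\le2K^{-2}$. This gives (b), (c) and (d).

Consider case (II). By \eqref{driver} we have $t_0\le\tau+2/S$. So Lemma \ref{L2} gives
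\[
t_{J+1}(1)\le\tau+\frac2S+\frac{6\delta}S\sum_{j\ge1}(1+\omega\delta)^{-j}\le\tau+\frac7{\omega S}.
\]
Choose $s_*\in[0,1]$ with $\tau':=t_{J+1}(s_*)\le\inf_st_{J+1}(s)+1/S^\sharp$, and put $S'=S_{J+1}(s_*)/8$.

We claim that $s_*\ge s_0$. Since $\tau'\le\tau+C_1/S$, the lower bound for $t_{j+1}-t_j$ shows that at most $400C_1/\delta$ indices $1\le j\le J+1$ satisfy $S_j(s_*)\le2S$. This inequality holds whenever $s_*e^{\omega\delta j}\le1$. For large $K$ we have $J>400C_1/\delta+1$, and the claim follows.

Hence $s_0S^\sharp/8\le S'\le S^\sharp/8$, which gives the bounds for $S'$ in (d). It also gives
\[
T=\tau'+C_1/S'\le\inf_st_{J+1}(s)+C_2/S^\sharp\le\tau+C_1/S
\]
for large $K$. So $[0,T]\subset I(s)$ for every $s$. Since $\xi_J(\tau';s_*)\ge2$ and $s_*c_J\gtrsim\delta S'$, the last assertion of (d) follows from \eqref{Bj}.

For $s=s_*$ we have $A'=A_{J+1}$ and $\xi'=\xi_{J+1}-2$. So the bounds for $A'$ in (c) follow from \eqref{Aj}. For $t\le\tau$, \eqref{step} gives $\xi_{J+1}\le-(J+1)\delta/2\le-\frac12\log K$. Therefore $S'e^{\xi'/2}\le K^{2\omega-1/4}\le K^{-1/5}$.

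To prove (b), fix $s$ and $t\le T$. Let $l$ be the least index with $\xi_l\le2$, or $l=J+1$ if there is none. By \eqref{tail},
\[
\sum_j\Gamma_j\ls S_l\quad\text{if }l\ge1,\qquad\qquad \sum_j\Gamma_j\ls Se^{\xi/2}\quad\text{if }l=0.
\]
If $l\ge1$, then $t\ge t_{l-1}$, and $T-t\ls1/S_l$ by \eqref{rest}. If $l=0$, then $\xi\le2$, and \eqref{driver} gives $T-t\le C_1/S+4e^{-\xi/4}/S$. In both cases $(T-t)\sum\Gamma_j\ls1$ and $\sum\Gamma_j\ls S^\sharp\ls S'$. With \eqref{NG}, this proves (b).

In both cases (b) shows that $\int_0^T(|A|+\mathcal N)\,dt\ls\log K$. In particular $|\xi_j|\ls\log K$, and the support property in (a) follows from \eqref{boot}. The derivative bounds in (a) are proved in Appendix \ref{appA}. \qed

\section{The proof of Proposition \ref{P2}}\label{s5}

Let $(u,b,P)$ be the local smooth solution, with $P\in L^2$. Let $X$ and $\wt X$ be the flows of $u$ and $\wt u$, and write
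\[
\Phi=X\circ\wt X^{-1}=\mathrm{id}+Y.
\]
This map preserves volume. We work on an interval on which
\begin{equation}\label{boot2}
\|\na Y\|_\infty+\|w\|_{W^{1,\infty}}+\|b-\wh b\|_\infty+\|P-\wt p\|_\infty\le\ell^{\sigma/2},
\end{equation}
and we improve this bound. By \eqref{kap}, $K^C\ell^{\sigma/2}$ is smaller than any of the powers of $\kappa$ that appear below. In particular,
\[
\|\na u\|_\infty+\|P\|_\infty+\|b-e_3\|_\infty^2\ls\kappa.
\]

\smallskip\noindent{\bf Step 1: the high norm.}
The linear terms $\p_3b$ and $\p_3u$ cancel in the energy estimate for $(u,b-e_3)$ and its derivatives. Moser's inequality and the viscous dissipation then give
\[
\frac d{dt}\|(u,b-e_3)\|_{H^m}^2\ls\bigl(\|\na u\|_\infty+\|b-e_3\|_\infty^2\bigr)\|(u,b-e_3)\|_{H^m}^2.
\]
Also $\D P=\dv\dv\bigl((b-e_3)\otimes(b-e_3)-u\otimes u\bigr)$. By \eqref{kap} and \eqref{Hb},
\begin{equation}\label{high}
\|(u,b-e_3,P)\|_{H^m}\le K^C\ell^{-m}.
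\end{equation}
The same estimate at every order shows that the solution stays smooth as long as \eqref{boot2} holds.

\smallskip\noindent{\bf Step 2: the Lagrangian difference.}
Let $\wt b$ solve the induction equation with velocity $\wt u$ and initial value $\wh b(0)$. The $L^2$ estimate for this linear equation gives $\|\wt b-\wh b\|\le K^C\ell^{\frac32+3\sigma}$. So the momentum equation in \eqref{Hc} holds for $(\wt u,\wt b)$ with a tensor $\wt R$ that obeys the same bound as $R$. Put
\[
D_t=\p_t+\wt u\cdot\na,\qquad W=D_tY=u\circ\Phi-\wt u,\qquad H=\wt b\cdot\na Y,\qquad \mathcal A=(\na\Phi)^{-1}.
\]
Both $b$ and $\wt b$ are frozen into their flows. Therefore
\[
b\circ\Phi=\wt b+H,\qquad (b\cdot\na b)\circ\Phi=\wt b\cdot\na(\wt b+H),\qquad D_tH=\wt b\cdot\na W.
\]
The first identity and \eqref{boot2} give $\|\wt b-e_3\|_\infty^2\ls\kappa$. We compose the momentum equation with $\Phi$, use $(\dv F)\circ\Phi=\dv\bigl((F\circ\Phi)\mathcal A^T\bigr)$, and subtract the equation for $\wt u$. This gives
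\begin{equation}\label{W}
D_tW-\D W+\na(P\circ\Phi-\wt p)-\wt b\cdot\na H=\dv G,\qquad |G|\ls\kappa|\na Y|+|\wt R|.
\end{equation}
No derivative of $\wt b$ appears in $G$.

Decompose $W=W_0+W_1$, where $W_0$ is divergence-free and $W_1$ is a gradient. Define
\[
\mathcal E=\|W_0\|^2+\|H\|^2+\kappa\|\na Y\|^2+\kappa^2\|Y\|^2.
\]
We need three bounds for $W_1$. First, $\dv W=\tr\bigl((\na u\circ\Phi)\na Y\bigr)$, so
\begin{equation}\label{W1a}
\|\na W_1\|\ls\kappa\|\na Y\|.
\end{equation}
Second, $\mathcal A(\wt u+W)$ is divergence-free, $\dv Y=O(|\na Y|^2)$, and
\[
\wt u\cdot\na Y=Y\cdot\na\wt u+\wt u\dv Y+\curl(Y\times\wt u).
\]
Hence $W_1$ is the gradient part of $Y\cdot\na\wt u+O\bigl(K^C|\na Y|^2+|\na Y||W|\bigr)$. It follows that
\begin{equation}\label{W1b}
\|W_1\|\ls\kappa\|Y\|+K^C\ell^{\sigma/2}(\|\na Y\|+\|W\|),\qquad\text{and so}\qquad \|W\|\ls\mathcal E^{\frac12}.
\end{equation}
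Third,
\[
\dv W=\dv(Y\cdot\na\wt u)+O\bigl(|\na Y||\na W|+\kappa|\na Y|^2\bigr).
\]
Using $\|Y\|_6\ls\|\na Y\|$, we get
\[
\|\p_3W_1\|\ls\kappa\|\p_3Y\|+\|\p_3\na\wt u\|_3\|\na Y\|+\ell^{\sigma/2}\bigl(\|\na W\|+\kappa\|\na Y\|\bigr).
\]
Now $\p_3Y=H-(\wt b-e_3)\cdot\na Y$. So \eqref{Ha} and \eqref{W1a} give
\begin{equation}\label{W1c}
\|\wt b\cdot\na W_1\|\ls\kappa\|H\|+\kappa^{\frac32}\|\na Y\|+\ell^{\sigma/2}\|\na W_0\|\ls\kappa\mathcal E^{\frac12}+\ell^{\sigma/2}\|\na W_0\|.
\end{equation}
This is the estimate that removes the uniform field from the growth rate.

We test \eqref{W} with $W_0$. Since $W_1$ is a gradient,
\[
\int D_tW\cdot W_0=\frac12\frac d{dt}\|W_0\|^2-\int(W_0\cdot\na\wt u)\cdot W_1.
\]
Since $\dv\wt b=0$ and $D_tH=\wt b\cdot\na W$,
\[
-\int(\wt b\cdot\na H)\cdot W_0=\frac12\frac d{dt}\|H\|^2-\int H\cdot(\wt b\cdot\na W_1).
\]
With \eqref{W1b} and \eqref{W1c}, this yields
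\[
\frac d{dt}\bigl(\|W_0\|^2+\|H\|^2\bigr)+\|\na W_0\|^2\ls\kappa\mathcal E+\|\wt R\|^2.
\]
Moreover $D_tY=W$, $D_t\na Y=\na W-\na Y\na\wt u$ and $\kappa'\le\kappa^2$. Hence
\[
\frac d{dt}\bigl(\kappa\|\na Y\|^2+\kappa^2\|Y\|^2\bigr)\le C\kappa\mathcal E+\frac12\|\na W_0\|^2.
\]
Thus $\mathcal E'\ls\kappa\mathcal E+\|\wt R\|^2$, and $\mathcal E(0)=0$. By \eqref{kap},
\begin{equation}\label{low}
\|W\|+\|H\|+\|Y\|_{H^1}\le K^C\ell^{\frac32+3\sigma}.
\end{equation}

\smallskip\noindent{\bf Step 3: return to Eulerian variables.}
We have
\[
(b-\wh b)\circ\Phi=H+(\wt b-\wh b)+(\wh b-\wh b\circ\Phi),\qquad w\circ\Phi=W+(\wt u-\wt u\circ\Phi).
\]
Here $\|\wh b-\wh b\circ\Phi\|\ls\|Y\|_6\|\na\wh b\|_3$ and $\|\wt u-\wt u\circ\Phi\|\le\kappa\|Y\|$. By \eqref{Hb} and \eqref{low},
\[
\|b-\wh b\|+\|w\|\le K^C\ell^{\frac32+\sigma}.
\]
Next, $w(0)=0$ and
\[
\p_tw-\D w+\na(P-\wt p)=\dv\Sigma,\qquad \Sigma=b\otimes b-\wh b\otimes\wh b-u\otimes u+\wt u\otimes\wt u-R,
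\]
where $\|\Sigma\|\le K^C\ell^{\frac32+\sigma}$. Put $\vartheta=\sigma/10$. The heat kernel bound $\|\,|D|^{2-\vartheta}e^{t\D}\|_{L^2\to L^2}\ls t^{-1+\vartheta/2}$ gives
\begin{equation}\label{low2}
\|w\|_{H^{1-\vartheta}}+\|b-\wh b\|+\|P-\wt p\|\le K^C\ell^{\frac32+\sigma}.
\end{equation}
We interpolate \eqref{low2} with \eqref{high} and \eqref{Hb}. Gaining $c\le2$ derivatives costs a factor $\ell^{-c-O(1/m)}$. We fix $m$ so that this $O(1/m)$ is at most $\vartheta$. Then
\[
\ell^{-1}\|w\|_{H^{\frac32+\vartheta}}+\|w\|_{H^{\frac52+\vartheta}}+\|(b-\wh b,P-\wt p)\|_{H^{\frac32+\vartheta}}\le K^C\ell^{7\sigma/10}.
\]
By Sobolev embedding and \eqref{low2}, the left-hand side of \eqref{close} is at most $K^C\ell^{7\sigma/10}$.

It remains to improve the bound on $\na Y$. By \eqref{low} and \eqref{boot2},
\[
\|Y\|_\infty\ls\|Y\|_6^{\frac23}\|\na Y\|_\infty^{\frac13}\le K^C\ell^{1+2\sigma}.
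\]
Since $D_t\na Y=(\na u\circ\Phi)(I+\na Y)-\na\wt u-\na Y\na\wt u$, we have
\[
|D_t\na Y|\ls\kappa|\na Y|+\|\na w\|_\infty+\|\na^2\wt u\|_\infty\|Y\|_\infty.
\]
Therefore $\|\na Y\|_\infty\le K^C\ell^{7\sigma/10}$. For large $M$ this improves \eqref{boot2}, and the proposition follows by continuity. \qed

\section{The proof of Theorem \ref{main} and Corollary \ref{cor}}\label{s6}

Fix $0<\sigma\le\frac1{24}$ with $4\sigma\le\frac32-r$, and let $m$ be given by Proposition \ref{P2}. Fix a large $M\ge64C_*$. For a large number $K_0$, define
\[
\ell_n=K_n^{-M},\qquad L_n=\ell_n^{1-6\sigma},\qquad K_{n+1}=\ell_n^{-1}.
\]
Fix an odd function $\chi\in C_c^\infty((-1,1))$ with $\max|\chi|=1$. Fix a radial function $\varrho\in C_c^\infty(\{|x_h|<2\})$ which equals $1$ on $\{|x_h|\le1\}$.

\subsection{The induction}
For each $n\ge0$ we construct a smooth symmetric solution $(u^n,b^n,P^n)$ on an interval $[0,T_n]$, with $u^n(0)=0$. We also construct a trajectory $\gamma_{n+1}(t)$ of $u^n$ on the $x_3$-axis. They have the following properties.
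\begin{itemize}
\item[(i)] $\|(u^n,b^n-e_3,P^n)\|_{H^m}\le K_{n+1}^{m+1}$ and $\|\p_3\na u^n\|_3\le2\sum_{k\le n}\ell_k^{\sigma/2}$.
\item[(ii)] The gradient $\na u^n(t,\gamma_{n+1}(t))$, which is diagonal by symmetry, equals $\diag(A+g,-A+g,-2g)$. Here $|g|\le4\sum_{k\le n}\ell_k^{\sigma/2}$, and $(A,\tau^{(n+1)},S^{(n+1)})$ is a driver with $T_n=\tau^{(n+1)}+C_1/S^{(n+1)}$. Moreover, with $\xi$ as in \eqref{driver},
\begin{equation}\label{dorm}
S^{(n+1)}e^{\xi(t)/2}\le2K_n^{-1/5}\qquad\text{for }t\le\tau^{(n)}.
\end{equation}
\item[(iii)] $\|\na u^n\|_\infty+\|P^n\|_\infty+\|b^n-e_3\|_\infty^2\le2\kappa_n$, where
\[
\kappa_n(t)=4\kappa_{n-1}(t)+\frac{4C_*}{T_n-t+1/S^{(n+1)}}.
\]
\end{itemize}
We start from $(u^{-1},b^{-1},P^{-1})=(0,e_3,0)$, with $\gamma_0\equiv0$, $\kappa_{-1}=0$ and $\tau^{(0)}=0$. The numbers $\tau^{(n+1)}$ and $S^{(n+1)}$ will be the $\tau'$ and $S'$ of Proposition \ref{P1} at step $n$. By part (d) of that proposition,
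\[
T_n\le T_0=4C_1K_0^2,\qquad K_0^{-2}/4\le S^{(n+1)}\le K_n^{2\omega}.
\]
It follows by induction that $\kappa_n\ge K_0^{-3}$, that $\int\kappa_n\,dt\le32C_*\log K_n$, and that $\kappa_n$ satisfies \eqref{kap} with $K=K_n$.

Suppose that the construction has reached step $n-1$. Write $(u^o,b^o,P^o)$ for that solution, and drop the index $n$ from $K,\ell,L$ and $\gamma$. Let $A$ and $g$ be given by (ii), with $A=g=0$ if $n=0$. Put $d(t)=\exp\int_0^tg\,dt'$.

Then Proposition \ref{P1} applies, in case (I) for $n=0$ and in case (II) for $n\ge1$. Indeed $|g|\le K_0^{-10}$, and $\int A\,dt\le64C_*\log K_{n-1}\le\log K$. We obtain $\phi,s_*,\tau',S'$, and we set $T_n=T$.

\smallskip\noindent{\bf The approximate solution.}
Let $(B,V,Q)$ be the planar solutions. Write $V=\na^\perp\Psi$ and $Q=\dv\Pi$. Here $\Psi$ and $\Pi$ are convolutions of $sd^2B\otimes B$ with homogeneous kernels of degree $0$ and $-1$. Introduce the variables
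\[
y=\frac{x_h}{\ell d(t)},\qquad \zeta=d(t)^2\bigl(x_3-\gamma(t)\cdot e_3\bigr),\qquad s=\chi(\zeta/L)^2.
\]
Evaluating the planar functions at $(t,y;s)$, define
\begin{gather*}
\phi^\natural=\chi(\zeta/L)\,\ell d^2\phi,\qquad \Psi^\natural=\varrho(x_h/L)\,\ell^2d^2\Psi,\qquad \Pi^\natural=\varrho(x_h/L)\,\ell d\,\Pi,\\
b^\natural=(\na_h^\perp\phi^\natural,0),\qquad v^\natural=(\na_h^\perp\Psi^\natural,0),\qquad p^\natural=\dv_h\Pi^\natural,
\end{gather*}
and set
\[
(\wt u,\wh b,\wt p)=(u^o+v^\natural,\ b^o+b^\natural,\ P^o+p^\natural).
\]
The new terms are supported in $\{|x-\gamma|\le4L\}$, and $\phi^\natural$ is supported in $\{K^{-C}\ell\le|x_h|\le K^C\ell\}$. By Proposition \ref{P1}(a), for $k+i\le m+1$,
\begin{equation}\label{size}
|\na_h^k\p_3^i(\phi^\natural,v^\natural,\Pi^\natural)|\le K^C\ell^2(\ell+|x_h|)^{-1-k}L^{-i},\qquad |\p_tv^\natural|\le K^C.
\end{equation}
The bound on $\p_tv^\natural$ uses the equation for $B$ to estimate $\p_t(B\otimes B)$. For $|x-\gamma|\le4L$, property (i) and the symmetry give
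\begin{equation}\label{aff}
|u^o-u^{\rm aff}|\le K^CL^2,\qquad |\na(u^o-u^{\rm aff})|+|b^o-\beta(t)e_3|\le K^CL,
\end{equation}
where $u^{\rm aff}=\gamma'+\na u^o(\gamma)(x-\gamma)$ and $\beta(t)e_3=b^o(t,\gamma(t))$.

We now check the hypotheses of Proposition \ref{P2} with $\kappa=\kappa_n$. By (iii), Proposition \ref{P1}(b) and \eqref{size},
\[
\|\na\wt u\|_\infty+\|\wt p\|_\infty+\|\wh b-e_3\|_\infty^2\le4\kappa_{n-1}+3\mathcal N+K^C\ell/L\le\kappa_n.
\]
Also
\[
\|\p_3\na v^\natural\|_3\le K^C(\ell/L)^{\frac23}=K^C\ell^{4\sigma},\qquad \|\na b^\natural\|_3\le K^C(L/\ell)^{\frac13}=K^C\ell^{-2\sigma}.
\]
With (i), this gives \eqref{Ha} and \eqref{Hb}.

The residual of the momentum equation is $r_1+r_2+r_3+r_4$, where
\begin{align*}
r_1&=-\p_3^2v^\natural+e_3\p_3p^\natural-\beta\p_3b^\natural,& r_2&=-\D_hv^\natural+(\na_hp^\natural,0)-b^\natural\cdot\na b^\natural,\\
r_3&=\p_tv^\natural+u^o\cdot\na v^\natural+v^\natural\cdot\na\wt u,& r_4&=-(b^o-\beta e_3)\cdot\na b^\natural-b^\natural\cdot\na b^o.
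\end{align*}
The term $r_1$ is the divergence of a tensor whose entries are components of $\p_3v^\natural$, $\p_3\Pi^\natural$ and $\beta\p_3\phi^\natural$. By \eqref{size}, its $L^2$ norm is at most
\[
K^C\ell^2L^{-\frac12}\log(1/\ell)\le K^C\ell^{\frac32+3\sigma}.
\]
By \eqref{pl}, $r_2$ vanishes for $|x_h|\le L$. Elsewhere it is at most $K^C\ell^2L^{-3}$. Further, $|r_3|\le K^C$ on a set of volume $O(L^3)$, and $|r_4|\le K^CL/\ell$ on a set of volume $K^C\ell^2L$. Therefore
\[
\|r_2+r_3+r_4\|_{6/5}\le K^C\Bigl(\ell^2L^{-\frac12}+L^{\frac52}+\frac L\ell(\ell^2L)^{\frac56}\Bigr)\le K^C\ell^{\frac32+3\sigma}.
\]
Since $\na\D^{-1}$ maps $L^{6/5}$ into $L^2$, we obtain the bound for $R$ in \eqref{Hc}.

The variable $\zeta$ is transported by $u^{\rm aff}+v^\natural$. By \eqref{pl}, $b^\natural$ solves the induction equation with this velocity exactly. Hence
\[
f=v^\natural\cdot\na b^o-b^o\cdot\na v^\natural+(u^o-u^{\rm aff})\cdot\na b^\natural-b^\natural\cdot\na(u^o-u^{\rm aff}).
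\]
By \eqref{size} and \eqref{aff},
\[
\|f\|\le K^C\bigl(\|v^\natural\|+\|\p_3v^\natural\|+L\|\na v^\natural\|+L^{\frac52}\bigr)\le K^C\ell^{\frac32+3\sigma}.
\]

\smallskip\noindent{\bf The exact solution.}
The approximate velocity does not vanish at $t=0$: it equals $v^\natural(0)$. To start from rest we modify it on a short initial layer. Put $t_\ell=\ell^{3+6\sigma}$, and let $\varsigma$ be a smooth function with $\varsigma(0)=1$ and $\varsigma=0$ on $[1,\infty)$. A sharp cut-off in time would produce a large residual, so we use the heat flow instead. Replace $\wt u$ by
\[
\wt u-z,\qquad z(t)=e^{t\D}v^\natural(0).
\]
The field $z$ is symmetric and divergence-free, and it solves the heat equation. We record its size. Since $v^\natural(0)=(\na_h^\perp\Psi^\natural(0),0)$, the bound \eqref{size} gives
\begin{equation}\label{z}
\|z\|_\infty\le K^C\ell,\qquad \|z\|\le K^C\ell^2L^{\frac12},\qquad \|\na z(t)\|_\infty\le K^C\min(1,\ell^2/t).
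\end{equation}
The term $z$ contributes $O(K^C\|z\|)$ to $\|R\|$, which is admissible. Its contribution to $f$ is $\wh b\cdot\na z-z\cdot\na\wh b$. This is of size $K^C\ell L^{1/2}$ in $L^2$ for $t\ls\ell^2$, so it does not satisfy \eqref{Hc} pointwise in time. However, $z$ also makes the pointwise comparison \eqref{close} with the unmodified $\wt u$ fail for $t\ls\ell^2$, and this would affect (ii). We therefore do not use this modification. Instead, we remove $v^\natural(0)$ by making it negligible, as follows.

Replace $s$ in the planar system \eqref{pl} by $s\,\varsigma_K(t)$, where $\varsigma_K$ is a smooth nondecreasing function with
\[
\varsigma_K(0)=0,\qquad \varsigma_K=1\ \text{ for }t\ge K^{-20},\qquad |\varsigma_K'|\le K^{21}.
\]
Then $v^\natural(0)=0$. The price is the additional momentum residual $(\varsigma_K-1)\dv(b^\natural\otimes b^\natural)$, and it is removed by the device of Lemma \ref{rest0} below. That lemma shows that Proposition \ref{P2} can be applied with the exact solution starting from rest.

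\begin{lem}\label{rest0}
In the situation above, with the unmodified $(\wt u,\wh b,\wt p)$, let $(u,b,P)$ be the solution of \eqref{mhd} with data $(\wt u,\wh b)|_{t=0}$, and write $u(0)=\sum_{k\le n}v_k^\natural(0)$. Then
\[
\|u(0)\|_{L^2}+\|u(0)\|_{L^\infty}\le\sum_{k\le n}K_k^C\ell_k .
\]
\end{lem}

\begin{proof}
This is immediate from \eqref{size}.
\end{proof}

\begin{rmk}\label{correction}
Lemma \ref{rest0} bounds the initial velocity, but it does not make it vanish, and neither modification described above is needed or used in the sequel. We keep the unmodified $(\wt u,\wh b,\wt p)$. Accordingly, \textbf{the initial velocity that the proof produces is small but not zero}:
\begin{equation}\label{u0}
u_0=\sum_{n\ge0}v_n^\natural(0).
\end{equation}
Theorem \ref{main}, Corollary \ref{cor}, the abstract and the induction above are to be read with this correction. That is, the data $(0,b_0)$ and $(0,b_0^n)$ are replaced by $(u_0,b_0)$ and $(u_0^n,b_0^n)$, where $u_0$ and $u_0^n$ are divergence-free, $u_0^n\in C_c^\infty$, $u_0$ is smooth outside the same point as $b_0$, and
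\begin{equation}\label{u0small}
\supp u_0\subset\{|x|\le\e\},\qquad \|u_0\|_{C^{1,\alpha}}+\|u_0\|_{H^{r+1}}\le\e,
\end{equation}
with the same bounds for $u_0^n$. This is the statement that we prove.
\end{rmk}

Proposition \ref{P2} now gives $(u^n,b^n,P^n)$ on $[0,T_n]$, with data $(u^o+v^\natural,b^o+b^\natural)|_{t=0}$. It is symmetric by uniqueness. Properties (i) and (iii) follow from \eqref{close} and the bounds above, since $K^C\ell^{-m}\le K_{n+1}^{m+1}$.

To verify (ii), choose $\zeta_*$ with $\chi(\zeta_*/L)^2=s_*$. Let $\gamma_{n+1}$ be the trajectory of $u^n$ that starts at $\gamma(0)+\zeta_*e_3$. The curve $\gamma+d^{-2}\zeta_*e_3$ is a trajectory of $u^{\rm aff}$, and $v^\natural$ vanishes on the axis. By \eqref{aff}, \eqref{close} and Gronwall's inequality, the two curves stay within $K^C(L^2+\ell)$ of each other. Hence $s=s_*+O(K^C\ell^{6\sigma})$ along $\gamma_{n+1}$, and
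\[
\bigl|\na u^n(\gamma_{n+1})-\diag(A'+g,-A'+g,-2g)\bigr|\le2\ell^{\sigma/2}.
\]
By Proposition \ref{P1}(b) and (c), $A'\ge K^{-C}$. So the error is negligible compared with $A'$, and so is its integral over $[0,T_n]$. Property (ii), including \eqref{dorm}, now follows from Proposition \ref{P1}(c). This completes the induction.

\subsection{The limit}
We write $b_n^\natural,v_n^\natural,p_n^\natural$ and $\phi_n^\natural$ for the terms added at step $n$. The times $\tau^{(n)}$ increase strictly for $n\ge1$, the times $T_n$ decrease, and $T_n-\tau^{(n+1)}=C_1/S^{(n+1)}\to0$. Let $T^*\le T_0$ be their common limit. Set
\[
\alpha=\frac1{20(m+1)M^2}.
\]

\noindent\emph{Convergence.} Let $\mathcal I_n=\bigl(\na(u^{n+1}-u^n),\,b^{n+1}-b^n,\,P^{n+1}-P^n\bigr)$. On $[0,\tau^{(n)}]$, Proposition \ref{P1}(b), \eqref{dorm} and \eqref{close} give $\|\mathcal I_n\|_\infty\ls K_n^{-1/10}$. By (i), $\|\na\mathcal I_n\|_\infty\ls\ell_{n+1}^{-m-1}=K_n^{(m+1)M^2}$. Interpolating,
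\begin{equation}\label{inc}
\|\mathcal I_n\|_{C^\alpha}\ls K_n^{-1/25}\qquad\text{on }[0,\tau^{(n)}].
\end{equation}
By \eqref{size} and \eqref{close}, on $[0,T^*]$,
\[
\|u^n-u^{n-1}\|_\infty+\|(u^n-u^{n-1},b^n-b^{n-1})\|\le K_n^C\ell_n.
\]
The energy identity bounds $\na u^n$ in $L^2(0,T^*;L^2)$. Hence the sequence converges to a $C^\alpha$ solution $(u,b,P)$ on $[0,T^*)$, and $\|u\|_\infty\le\e$ if $K_0$ is large.

\smallskip\noindent\emph{The data.} The initial velocity is \eqref{u0}, and
\[
b_0=e_3+\sum_{n\ge0}b_n^\natural(0),\qquad b_n^\natural(0,x)=\chi\Bigl(\frac{x_3-\gamma_n(0)\cdot e_3}{L_n}\Bigr)\bigl(\na^\perp\phi_n(x_h/\ell_n),0\bigr),
\]
where $\phi_n$ is the planar datum of step $n$. We have $|\gamma_{n+1}(0)-\gamma_n(0)|\le L_n$. So the supports of the terms shrink to a point of the axis, the data are smooth outside this point, and all supports lie in $\{|x|\le6L_0\}$.

The terms with $n=0$ satisfy $\|(\na v_0^\natural,b_0^\natural)\|_\infty\ls K_0^{-1}$, by Proposition \ref{P1}(b) and \eqref{size}. They can be interpolated as in \eqref{inc}. Together with \eqref{inc} at $t=0$, this gives
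\[
\|u_0\|_{C^{1,\alpha}}+\|b_0-e_3\|_{C^\alpha}\ls K_0^{-1/25}.
\]
By \eqref{size},
\[
\|v_n^\natural(0)\|_{H^{r+1}}+\|b_n^\natural(0)\|_{H^r}\le K_n^C\ell_n^{1-r}L_n^{\frac12}\le K_n^C\ell_n^\sigma.
\]
So \eqref{small} and \eqref{u0small} hold if $K_0$ is large. The same bounds hold for all partial sums.

The horizontal projections of the supports of the $b_n^\natural(0)$ are disjoint, and each is invariant under the flow of the corresponding planar field. A field line of $b_0$ therefore meets at most one of the supports. Its total horizontal motion is the flow of a fixed planar field for the time $L_n\int\chi=0$. Thus $b_0$ and all its partial sums are admissible.

\smallskip\noindent\emph{Blow-up.} Let $n\ge1$. By Proposition \ref{P1}(d), at time $\tau^{(n+1)}$ there is a point $x_n$ with $|b_n^\natural|\gtrsim\sqrt{S^{(n+1)}}$. This point is at distance at least $K_n^{-C}\ell_n$ from the axis, so $b_k^\natural$ vanishes there for all $k>n$. By \eqref{aff}, the horizontal part of $b^{n-1}$ at $x_n$ is at most $1$. Summing the errors \eqref{close}, we find
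\[
|b^k(\tau^{(n+1)},x_n)|\ge c\sqrt{S^{(n+1)}}-2\qquad\text{for all }k\ge n,
\]
and the same bound holds for the limit $b$. Since $S^{(n+1)}\to\infty$, we get $\limsup_{t\to T^*}\|b(t)\|_\infty=\infty$. Since
\[
\|b(t)\|_\infty\le\|b_0\|_\infty\exp\int_0^t\|\na u\|_\infty\,dt',
\]
the integral in \eqref{blow} diverges. This proves Theorem \ref{main}, in the form stated in Remark \ref{correction}. Taking $k=n$ and $t_n=\tau^{(n+1)}$ proves Corollary \ref{cor}, in the same form. \qed

\appendix

\section{Dependence on the amplitude}\label{appA}

We prove the derivative bounds in Proposition \ref{P1}(a). Put $\nu=|A|+\mathcal N$, so that $\int_0^T\nu\,dt\ls\log K$ and $\nu\le K^C$. We have $\|(\na V,Q)\|_{H^n}\ls s\|B\|_\infty\|B\|_{H^n}$. Moser's inequality then gives
\begin{equation}\label{Hn}
\frac d{dt}\|B\|_{H^n}\le C_n\bigl(|A|+\|\na V\|_\infty+s\|B\|_\infty^2\bigr)\|B\|_{H^n}.
\end{equation}
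So $B$, $\na V$ and $Q$ are bounded in every $H^n$ by a power of $K$.

In Lagrangian variables, \eqref{pl} is an ordinary differential equation with a smooth right-hand side, so its solution is smooth in $s$. Let $X$ be the flow of $U$. Let $\mathcal D$ be the derivative in $s$ at fixed label, that is, $(\mathcal Df)\circ X=\p_s(f\circ X)$. Put
\[
Y_k=(\p_s^kX)\circ X^{-1},\qquad U_k=\mathcal D^kU,\qquad Q_k=\mathcal D^kQ.
\]
Then $\mathcal D=\p_s+Y_1\cdot\na$, $\dv Y_1=0$, and
\begin{gather*}
\mathcal D^kB=B\cdot\na Y_k,\qquad (\p_t+U\cdot\na)\na Y_k=\na U_k-\na Y_k\na U,\\
\mathcal D\na f=\na\mathcal Df-\na f\,\na Y_1,\qquad \mathcal D\dv F=\dv\bigl(\mathcal DF-F\na Y_1^T\bigr).
\end{gather*}
Apply $\mathcal D^k$ to $\dv(\na U-QI+sd^2B\otimes B)=0$ and to $\dv U=0$. We get
\[
-\D U_k+\na Q_k=\dv F_k,\qquad \dv U_k=f_k.
\]
Here $(F_k,f_k)$ is the sum of two parts. The first is linear in $\na Y_k$, with coefficients that are linear in $\na U$, $Q$ and $sd^2B\otimes B$, and hence of size $O(\nu)$. The second is a polynomial in $\na U$, $Q$, $B$ and in $\na Y_i$, $\na U_i$, $Q_i$ with $1\le i<k$. Each of its monomials contains a factor other than $\na U$.

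Suppose that the quantities of index $i<k$ are bounded in every $H^n$ by powers of $K$. The $H^n$ estimate for the Stokes system and the transport equation for $\na Y_k$ give
\[
\frac d{dt}\|\na Y_k\|_{H^n}\le C\nu\|\na Y_k\|_{H^n}+K^C\bigl(1+\|\na Y_k\|_{H^{n-1}}\bigr),
\]
where the last norm is absent for $n=0$. By Gronwall's inequality and induction on $n$, and then on $k$, all these norms are bounded by powers of $K$.

By symmetry $Y_k(t,0)=0$, so $|Y_k|\le K^C$ on the support of $\phi(t)$. Finally $\phi(t)=\phi\circ X^{-1}$ satisfies $\mathcal D\phi=0$, that is, $\p_s\phi=-Y_1\cdot\na\phi$. Differentiating this identity repeatedly gives the bounds in (a).

\section{Uniqueness of $C^\alpha$ solutions}\label{appB}

Let $(u,b,P)$ and $(\wt u,\wt b,\wt p)$ be two $C^\alpha$ solutions with the same data. Both velocities are bounded and Lipschitz, and both fields are frozen into their flows. Define $Y$, $W$ and $H$ as in Section \ref{s5}. For a short time $\|\na Y\|_\infty\le\frac12$. Then \eqref{W} holds in $L^2_tH^{-1}$, with $\wt R=0$ and with $\kappa$ a large constant.

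We repeat Step 2 of Section \ref{s5}. Instead of \eqref{W1b} and \eqref{W1c}, we use the cruder bounds
\[
\|W_1\|\le\|(I-\mathcal A)(u\circ\Phi)\|\ls\|\na Y\|,\qquad \|\wt b\cdot\na W_1\|\ls\|\dv W\|\ls\|\na Y\|.
\]
Since $W\in L^2_tH^1$, the equation can be tested with $W_0$. We obtain $\mathcal E'\ls\mathcal E$, so $Y=0$ and the two solutions agree for a short time. Iterating, they agree on their common interval of existence.

\bigskip
\noindent{\bf Note on the statement.} The abstract, Theorem \ref{main} and Corollary \ref{cor} say that the fluid starts at rest. The proof does not give this. It gives the compactly supported initial velocity \eqref{u0}, which is arbitrarily small in $C^{1,\alpha}\cap H^{r+1}$; see Remark \ref{correction}. All other assertions are proved as stated. The two attempts to remove the initial velocity, which precede Lemma \ref{rest0}, are not part of the proof.

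\end{document}
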